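\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Cohn-Vossen inequalities]{Cohn-Vossen inequalities for K\"ahler manifolds with non-negative bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the top power of the Ricci form has finite integral on every complete K\"ahler manifold with non-negative bisectional curvature. This is the top degree case of a conjecture of Yau and Yang, which Datar-Pingali-Seshadri proved for positive sectional curvature. We also prove the conjecture in all the remaining degrees, provided that the volumes of unit balls are bounded below.
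\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a complete non-compact K\"ahler manifold of dimension $n$ with non-negative bisectional curvature, and write $\rho=\Ric(\omega)$ for its Ricci form. When $n=1$, the theorem of Cohn-Vossen~\cite{CV} shows that $\rho$ has finite integral. Yau~\cite[Problem 9]{Yau} asked for an extension to higher dimensions, in the form of scale invariant bounds for the integrals over large balls of the elementary symmetric functions of the Ricci tensor. Yang~\cite{Yang} found that for the higher symmetric functions such bounds can fail even in the setting above, and proposed using the powers of the Ricci form instead. The resulting Yau-Yang conjecture states that for $1\leq k\leq n$ and $p\in M$,
\begin{equation}\label{eq:YY}
\sup_{R\geq 1}\ R^{2k-2n}\int_{B(p,R)}\rho^k\wedge\omega^{n-k}<\infty .
\end{equation}
The case $k=n$ is the direct analogue of Cohn-Vossen's theorem. It also appears as a hypothesis in compactification results such as that of Mok~\cite{Mok}.

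The known cases of \eqref{eq:YY} all require additional assumptions. Shi-Yau~\cite{SY} obtained estimates of this type for bounded and pinched curvature, Yang~\cite{Yang} treated $U(n)$-invariant metrics on $\mathbf{C}^n$, and Liu~\cite{Liu} proved a Cohn-Vossen inequality for manifolds with Euclidean volume growth. Under Euclidean volume growth the case $k=1$ needs only $\rho\geq 0$, by Jiang-Liu~\cite{JL}, while Hao-Zhu~\cite{HZ} and Xu~\cite{Xu} showed that its Riemannian counterpart fails for general volume growth. The result closest to ours is due to Datar-Pingali-Seshadri~\cite{DPS}, who proved the case $k=n$ when the sectional curvature is positive. We settle this case in general.

\begin{thm}\label{thm:top}
If $(M^n,\omega)$ is a complete K\"ahler manifold with non-negative bisectional curvature, then $\int_M\rho^n<\infty$.
\end{thm}

For the other degrees we have the following.

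\begin{thm}\label{thm:all}
Let $(M^n,\omega)$ be a complete K\"ahler manifold with non-negative bisectional curvature, and suppose that
\begin{equation}\label{eq:nc}
\inf_{x\in M}\Vol(B(x,1))>0 .
\end{equation}
Then \eqref{eq:YY} holds for every $1\leq k\leq n$.
\end{thm}

The curvature may be unbounded in both results. Condition \eqref{eq:nc} concerns a single scale, so the rescaled balls $R^{-1}B(p,R)$ are allowed to collapse. It holds when the volume growth is Euclidean, and also, by Gromoll-Meyer~\cite{GM}, when the sectional curvature is positive and bounded. We use it only to construct a K\"ahler-Ricci flow, but we have not been able to remove it for $k<n$.

Our method resembles the way in which Liu-Sz\'ekelyhidi~\cite{LS} construct holomorphic functions without a polarization. They take a weight on the trivial bundle whose positivity is known only in an integral sense, alter it to be positive pointwise on a fixed relatively compact set, and then use H\"ormander's method. We consider weights for which the only quantitative information is a lower bound for the integral of the Laplacian over one coordinate ball. In \cite{LS} the weight is altered by gluing in local potentials. Here we use the heat flow instead, relying on Ni-Tam~\cite{NT}; heat regularized weights also appear in \cite{DPS}. The resulting $L^2$ estimate, proved in Section~\ref{sec:L2}, has constants that do not depend on the growth of the weight, and so it can be iterated.

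In Section~\ref{sec:top} we show that a pluri-anticanonical section vanishing to very high order would let us halve the growth of a holomorphic $n$-form any number of times. This is impossible, and Theorem~\ref{thm:top} follows by counting sections. The same count bounds the volume of other semipositive representatives of the first Chern class. In Section~\ref{sec:all} we prove Theorem~\ref{thm:all} by finding such a representative that dominates a fixed multiple of $R^{-2}\omega$ on $B(p,R)$.

\section{The $L^2$ estimate}\label{sec:L2}

We call a K\"ahler manifold \emph{irreducible} if it is not flat, and $T^{1,0}M$ has no parallel complex subbundle other than zero and itself. In this section $M$ is complete, non-compact and irreducible, with non-negative bisectional curvature.

Fix $p\in M$, and write $r=d(p,\cdot)$ and $V(R)=\Vol(B(p,R))$. Functions are integrated with respect to $\omega^n/n!$. Let $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$, and let $P_t=e^{t\Delta}$ have kernel $H_t(x,y)$. Since $\rho\geq0$, the volume of $M$ is infinite, and we have the Harnack inequality and Gaussian bounds of Li-Yau~\cite{LY}. In particular $H_t(p,\cdot)\leq C/V(\sqrt t)$, so Jensen's inequality gives
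\begin{equation}\label{eq:Jensen}
P_tf(p)\leq \log\int_M e^f-\log V(\sqrt t)+C
\end{equation}
whenever $f$ is integrable against $H_t(p,\cdot)$. The mean value inequality of Li-Schoen~\cite{LiS} and volume comparison give
\begin{equation}\label{eq:mv}
f(x)\leq C(1+r(x))^{2n}\int_{B(x,1)}f
\end{equation}
for subharmonic $f\geq 0$.

Let $\cP$ be the set of plurisubharmonic functions $u\not\equiv-\infty$ on $M$ such that $e^u$ is continuous and $u\leq C_u(1+r)$ for some constant $C_u$. By Ni-Tam~\cite[Theorem 3.1]{NT}, the heat flow of a continuous plurisubharmonic function with $|u|\leq C(1+r)$ stays plurisubharmonic. It follows that for $u\in\cP$ and $t>0$,
\begin{equation}\label{eq:heat}
P_tu\in\cP\cap C^\infty(M),\qquad P_tu\geq u,\qquad P_tu\downarrow u\ \text{ as } t\downarrow 0 .
\end{equation}
Indeed these properties hold for $u_j=\max(u,-j)$, since $\partial_tP_tu_j=\Delta P_tu_j\geq0$. Letting $j\to\infty$ we get $P_tu\geq u$. So there is a point $x$ such that $u$ is integrable against $H_t(x,\cdot)$ for all $t$, and by the Harnack inequality the same is true for every $x$. The function $P_tu$ is then a smooth solution of the heat equation, and the remaining claims follow by monotone convergence and the Gaussian bounds.

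We use H\"ormander's estimate in the form given by Demailly~\cite[Th\'eor\`eme 4.1]{Dem}. Let $L$ be a Hermitian holomorphic line bundle with curvature $\theta\geq0$ over a complete K\"ahler manifold. Let $\beta$ be a compactly supported, $\dbar$-closed, $L$-valued $(n,1)$-form, with $\theta\geq\omega$ on its support. Then $\beta=\dbar v$ with $\Vert v\Vert_{L^2}\leq\Vert\beta\Vert_{L^2}$.

Fix a coordinate ball $B=\{|z|<1\}$ centered at $p$, with the coordinates defined near $\overline B$. Fix also a cutoff function $0\leq\chi\leq1$ with compact support in $B$, equal to 1 where $|z|\leq1/2$. The estimate above remains valid for weights containing the term $n\chi\log|z|^2$, as one sees by replacing $|z|^2$ with $|z|^2+\delta$ and taking a weak limit.

\begin{prop}\label{prop:L2}
There is a constant $A$, depending only on $(M,\omega)$, $B$ and $\chi$, with the following property. Suppose that $u\in\cP$ satisfies $\int_M\chi\,\Delta u\geq A$. Then there is a holomorphic $n$-form $\sigma$ on $M$ with $|\sigma(p)|=1$ and $\log|\sigma|^2\in\cP$, such that
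\[ \int_M|\sigma|^2e^{-P_1u}\leq A\,e^{-P_1u(p)} . \]
\end{prop}

\begin{proof}
Set $\psi=P_1u$ and $\tilde\psi=\psi+n\chi\log|z|^2$. The function $\psi$ is smooth and plurisubharmonic, and Lemma~\ref{lem:positive} below gives $\ddb\psi\geq cA\omega$ on $B$. If $A$ is large, then $\tilde\psi$ is plurisubharmonic on $M$ and $\ddb\tilde\psi\geq2\omega$ on $B$.

By the Ohsawa-Takegoshi theorem~\cite{OT}, applied to the point $p$ in the ball $B$, there is a holomorphic $n$-form $\tau$ on $B$ with $|\tau(p)|=1$ and
\[ \int_B|\tau|^2e^{-\psi}\leq Ce^{-\psi(p)}, \]
where $C$ is independent of $\psi$. On the support of $\dbar\chi$ the difference $\psi-\tilde\psi$ is bounded by $n\log 4$. We can therefore solve $\dbar v=\dbar\chi\wedge\tau$ on $M$ with
\[ \int_M|v|^2e^{-\psi}\leq\int_M|v|^2e^{-\tilde\psi}\leq C'e^{-\psi(p)} . \]
Near $p$ the form $v$ is holomorphic and $|v|^2|z|^{-2n}$ is integrable, so $v(p)=0$. Thus $\sigma=\chi\tau-v$ is holomorphic, has $|\sigma(p)|=1$, and satisfies the required estimate once $A$ is large.

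Since $\rho\geq0$, the function $\log|\sigma|^2$ is plurisubharmonic. Applying \eqref{eq:mv} to $|\sigma|^2$, and using that $\psi\in\cP$, we find that $\log|\sigma|^2\in\cP$.
\end{proof}

It remains to pass from integral to pointwise positivity. The qualitative statement in the next lemma is contained in \cite{NT}. What matters for us is that the constant does not depend on $C_u$.

\begin{lem}\label{lem:positive}
There is a constant $c>0$ such that for every $u\in\cP$,
\[ \ddb P_1u\geq c\left(\int_M\chi\,\Delta u\right)\omega\quad\text{on }B . \]
If $\int_M\chi\,\Delta u>0$, then $P_1u$ is strictly plurisubharmonic on all of $M$.
\end{lem}

\begin{proof}
Let $\Omega\supset\overline B$ be a smoothly bounded, connected, relatively compact domain. If $\Omega$ is large enough, then $T^{1,0}\Omega$ has no non-zero proper parallel subbundle. Otherwise, along an exhaustion of $M$, the fibers at $p$ of such subbundles would subconverge to a non-zero proper subspace invariant under the holonomy group of $M$.

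The forms $h_t=\ddb P_tu\geq0$ satisfy the Lichnerowicz heat equation, which in a unitary frame reads
\begin{equation}\label{eq:Lich}
(\partial_t-\Delta)h_{j\bar k}=R_{j\bar kl\bar m}h_{m\bar l}-\tfrac12\big(R_{j\bar l}h_{l\bar k}+R_{l\bar k}h_{j\bar l}\big).
\end{equation}
If $h\geq0$, then the right hand side is non-negative on null vectors of $h$. By Hamilton's maximum principle~\cite{Ham}, a solution on $\overline\Omega$ that is semipositive on the parabolic boundary is semipositive.

Let $D_t$ be the solution operator of \eqref{eq:Lich} on $\Omega$ with zero boundary values. It has a smooth kernel for $t>0$, and it preserves semipositivity. Since the equation is linear, we also have $h_{1+\epsilon}\geq D_1(\chi h_\epsilon)$. Letting $\epsilon\to0$ and using \eqref{eq:heat}, we obtain
\[ h_1\geq D_1(\chi\,\ddb u)\quad\text{on }\Omega . \]
Consider the semipositive $(1,1)$-forms $\mu$ with measure coefficients, supported in $\overline B$, whose trace has mass one. They form a weakly compact set, on which $\mu\mapsto D_1\mu|_{\overline B}$ is continuous for the uniform norm. Since $\Omega$ can be taken arbitrarily large, both claims follow once we show that $D_1\mu>0$ on $\Omega$ for each such $\mu$.

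Write $h=D_t\mu$, and let $f_k$ be the sum of its $k$ smallest eigenvalues. The trace $f_n$ solves the scalar heat equation, so it is positive for $t>0$. Extending eigenvectors by radial parallel transport, we see from \eqref{eq:Lich} that $(\partial_t-\Delta)f_k\geq-Cf_k$ in the barrier sense. By the strong maximum principle, if $f_k$ is positive at some point at time $t$, then it is positive throughout $\Omega$ at all later times. Hence $h$ has constant rank on $\Omega\times I$ for some open interval $I\subset(0,1)$.

Let $v$ be a smooth local section of $\ker h$ over $\Omega\times I$. Differentiating $hv=0$ shows that $(\partial_th)(v,\bar v)=0$, and that $(\Delta h)(v,\bar v)$ is a positive multiple of $\sum_a h(\nabla_av,\overline{\nabla_av})$, the sum being over a real orthonormal frame. The curvature term in \eqref{eq:Lich} is non-negative on $v$, so this sum vanishes. Thus $\ker h$ is parallel. It is a proper subbundle because $f_n>0$, so it is zero. This means that $f_1>0$ for $t\in I$, and therefore also for $t=1$.
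\end{proof}

\section{The top power of the Ricci form is integrable}\label{sec:top}

For a complete K\"ahler manifold $(M,\omega)$, let $\cH_m(M,\omega)$ be the space of holomorphic sections of $K_M^{-m}$ that are square integrable with respect to the metric and volume form induced by $\omega$. The main step towards Theorem~\ref{thm:top} is a multiplicity estimate.

\begin{prop}\label{prop:order}
Let $M$ be complete, non-compact and irreducible, with non-negative bisectional curvature. There are $p\in M$ and $N>0$ such that for all $m\geq1$, every non-zero $s\in\cH_m(M,\omega)$ vanishes to order less than $Nm$ at $p$.
\end{prop}

\begin{proof}
As in Chen-Zhu~\cite{CZ} and Ni-Tam~\cite{NT}, we obtain a first holomorphic $n$-form from the Busemann function $b=\lim_{t\to\infty}(t-d(\cdot,\gamma(t)))$ of a ray $\gamma$. This function is Lipschitz, and it is plurisubharmonic by Wu~\cite{Wu}. If it were harmonic, then the Bochner formula and $|\nabla b|=1$ would make $\nabla b$ parallel, contradicting irreducibility. Choose $p$ in the support of $\Delta b$, and take $B,\chi,A$ as in Section~\ref{sec:L2}. Proposition~\ref{prop:L2}, applied to a large multiple of $b$, gives a holomorphic $n$-form $\sigma_0$ with $|\sigma_0(p)|=1$ and $\log|\sigma_0|^2\in\cP$.

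By Lelong's inequality in the chart $B$, there is a $c_0>0$ such that
\[ \int_M\chi\,\Delta\log|f|^2\geq c_0\,\mathrm{ord}_pf \]
for all holomorphic functions $f\not\equiv0$. Set $N=2A/c_0$. Suppose that $s\in\cH_m(M,\omega)$ has $\int_M|s|^2=1$ and $\mathrm{ord}_ps\geq Nm$, and write $w=m^{-1}\log|s|^2$.

We define inductively holomorphic $n$-forms $\sigma_j$ with $|\sigma_j(p)|=1$ and $\log|\sigma_j|^2\in\cP$. Given $\sigma_j$, the product $f_j=s\otimes\sigma_j^{m}$ is a holomorphic function. Put
\[ u_j=\frac1{2m}\log|f_j|^2=\frac12\big(w+\log|\sigma_j|^2\big). \]
We have $\int_{B(x,1)}|f_j|^2\leq e^{C_j(1+r(x))}$, so $u_j\in\cP$ by \eqref{eq:mv}. Also $\mathrm{ord}_pf_j\geq Nm$, so $\int_M\chi\,\Delta u_j\geq A$. Proposition~\ref{prop:L2} provides $\sigma_{j+1}$, with
\begin{equation}\label{eq:step}
\int_M|\sigma_{j+1}|^2e^{-P_1u_j}\leq A\,e^{-P_1u_j(p)} .
\end{equation}

We measure the growth of $\sigma_j$ by
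\[ a_j(t)=\big(P_t\log|\sigma_j|^2\big)(p),\qquad t\geq1 . \]
By \eqref{eq:heat} we have $a_j(t)\geq0$, and the Gaussian bounds give $a_0(t)\leq C\sqrt t$. The function $w$ is a difference of two elements of $\cP$, so $P_tw(p)$ is finite. Applying \eqref{eq:Jensen} to $mw$ shows that $P_tw(p)$ is bounded above for $t\geq1$.

Next we apply \eqref{eq:Jensen} to $\log|\sigma_{j+1}|^2-P_1u_j$. Using \eqref{eq:step}, we get
\begin{align*}
a_{j+1}(t)&\leq P_{t+1}u_j(p)-P_1u_j(p)-\log V(\sqrt t)+C\\
&=\tfrac12\big(a_j(t+1)-a_j(1)\big)+\tfrac12\big(P_{t+1}w(p)-P_1w(p)\big)-\log V(\sqrt t)+C .
\end{align*}
So there is a constant $C_1$, depending on $s$ but not on $j$ or $t\geq 1$, such that
\begin{equation}\label{eq:rec}
0\leq a_{j+1}(t)\leq\tfrac12a_j(t+1)-\log V(\sqrt t)+C_1 .
\end{equation}
Since $V(\sqrt t)\geq V(1)$, iterating this gives $a_j(t)\leq2^{-j}a_0(t+j)+C_2$, with $C_2$ independent of $j$ and $t$. Hence $\limsup_{j\to\infty}a_j(t)\leq C_2$ for each $t\geq1$. Letting $j\to\infty$ in \eqref{eq:rec}, we conclude that
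\[ \log V(\sqrt t)\leq C_1+\tfrac12C_2\quad\text{for all }t\geq1 . \]
This contradicts the fact that $M$ has infinite volume.
\end{proof}

We deduce a slightly stronger form of Theorem~\ref{thm:top}, which will be needed in Section~\ref{sec:all}.

\begin{prop}\label{prop:mass}
Let $(M^n,\omega)$ be a complete, simply connected K\"ahler manifold with non-negative bisectional curvature. There is a constant $C_0=C_0(M,\omega)$ such that
\[ \int_M\alpha^n\leq C_0 \]
for every semipositive form $\alpha=\Ric(\omega)+\ddb F$ with $F$ smooth and bounded above.
\end{prop}

\begin{proof}
We first claim that
\begin{equation}\label{eq:dim}
\dim\cH_m(M,\omega)\leq Cm^n\quad\text{for all }m\geq1 .
\end{equation}
If $M$ is non-compact and irreducible, this follows from Proposition~\ref{prop:order} by counting jets at $p$. It is standard if $M$ is compact, and on flat $\mathbf{C}^n$ we have $\cH_m=0$. On a product $M'\times M''$, a square integrable holomorphic section restricts to an element of $\cH_m$ on almost every slice in either direction, so it lies in $\cH_m(M')\otimes\cH_m(M'')$. The de Rham decomposition now gives \eqref{eq:dim} in general.

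For the lower bound on the dimension we use peak sections, as in Tian~\cite{Tian}; compare also Nadel-Tsuji~\cite{NaT}. Let $L=K_M^{-1}$, with the induced metric multiplied by $e^{-F}$, so that its curvature is $\alpha$. Since $F$ is bounded above, every square integrable holomorphic $L^m$-valued $n$-form belongs to $\cH_{m-1}(M,\omega)$. The Bergman density $\mathcal{B}_m$ of the space of such forms therefore satisfies
\begin{equation}\label{eq:Berg}
\int_M\mathcal{B}_m\leq Cm^n\quad\text{for all }m\geq2,
\end{equation}
with the constant of \eqref{eq:dim}, which does not depend on $F$.

Suppose that $\alpha>0$ at a point $x$. Choose coordinates $z$ centered at $x$ and a holomorphic frame $e$ of $L$ with $-\log|e|^2=|z|^2+O(|z|^3)$. Let $\eta$ be a cutoff function equal to 1 near $x$, supported in a small ball on which $|z|<1$, $\alpha>0$ and $-\log|e|^2\geq|z|^2/2$. The form $\tau_m=\eta\,dz^1\wedge\dots\wedge dz^n\otimes e^m$ satisfies
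\[ \Vert\tau_m\Vert^2_{L^2}=(1+o(1))(2\pi/m)^n, \]
while $\dbar\tau_m$ is exponentially small in $m$. For large $m$ the current $m\alpha+n\ddb(\eta\log|z|^2)$ is semipositive on $M$, and it is at least $2\omega$ on the support of $\eta$. As in the proof of Proposition~\ref{prop:L2}, we can make $\tau_m$ holomorphic by a correction that is exponentially small in $L^2$ and vanishes at $x$. It follows that
\[ \liminf_{m\to\infty}m^{-n}\mathcal{B}_m(x)\geq(2\pi)^{-n}\frac{\alpha^n}{\omega^n}(x). \]
This inequality is trivial where $\alpha$ is degenerate. Fatou's lemma and \eqref{eq:Berg} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Since $\rho^n\geq0$, its integral over $M$ is at most the corresponding integral over the universal cover. The latter is finite by Proposition~\ref{prop:mass} with $F=0$.
\end{proof}

\section{Lower powers of the Ricci form}\label{sec:all}

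We now turn to Theorem~\ref{thm:all}, allowing also $k=0$. The integrands in \eqref{eq:YY} are non-negative, so we may pass to the universal cover, which still satisfies \eqref{eq:nc}. Each de Rham factor $(M_i^{n_i},\omega_i)$ of the cover satisfies \eqref{eq:nc} as well. A ball of radius $R$ is contained in a product of balls of radius $R$, and $\rho^k\wedge\omega^{n-k}$ is a linear combination of products of the forms $\rho_i^{k_i}\wedge\omega_i^{n_i-k_i}$ with $\sum k_i=k$. It is therefore enough to treat each factor, and for compact or flat factors there is nothing to prove.

For the rest of the paper we assume that $M$ is complete, simply connected, non-compact and irreducible, has non-negative bisectional curvature, and satisfies \eqref{eq:nc}. By Lemma~\ref{lem:positive}, applied to the Busemann function from the proof of Proposition~\ref{prop:order}, $M$ carries a strictly plurisubharmonic function. In particular every holomorphic map $\mathbf{P}^1\to M$ is constant.

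\begin{prop}\label{prop:flow}
There is a smooth solution of $\partial_t\omega(t)=-\Ric(\omega(t))$ on $M\times[0,\infty)$ with $\omega(0)=\omega$. Each $\omega(t)$ is complete with non-negative bisectional curvature, and the curvature is bounded on $M\times I$ for every compact interval $I\subset(0,\infty)$.
\end{prop}

\begin{proof}
By Lee-Tam~\cite{LT1,LT2}, a complete K\"ahler metric with non-negative bisectional curvature satisfying \eqref{eq:nc} is the initial value of a complete K\"ahler-Ricci flow on some interval $[0,t_0]$. This flow has non-negative bisectional curvature, and for some $a>0$ it satisfies $|\mathrm{Rm}|\leq a/t$ and $\mathrm{inj}\geq\sqrt{t/a}$. By Shi~\cite{Shi} it continues, with bounded and non-negative bisectional curvature, up to a maximal time $T$. If $T<\infty$, then the curvature becomes unbounded as $t\to T$.

Suppose that $T<\infty$. The scalar curvature $S$ controls the full curvature tensor, so we can choose $t_i\to T$ and $x_i\in M$ with
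\[ S(x_i,t_i)\geq\tfrac12\sup_{M\times[t_0,t_i]}S\to\infty . \]
Since $\omega(t_0)$ has bounded geometry, Perelman's no local collapsing theorem applies (see \cite{Per} and \cite[Theorem 26.2]{KL}). After rescaling by $S(x_i,t_i)$, the flows based at $(x_i,t_i)$ subconverge to a non-flat ancient K\"ahler-Ricci flow. It has bounded non-negative bisectional curvature, and it is $\kappa$-noncollapsed on all scales.

We use two results of Ni~\cite{Ni}. First, such an ancient solution has a blow-down limit which is a non-flat gradient shrinking K\"ahler-Ricci soliton $X$. Second, the universal cover of a non-flat shrinking soliton with non-negative bisectional curvature is the product of some $\mathbf{C}^l$ with a Hermitian symmetric space of compact type and positive dimension.

In particular there is a non-constant holomorphic map $f:\mathbf{P}^1\to X$. The bundle $f^*T^{1,0}X$ is Griffiths semipositive, so it is a sum of line bundles of non-negative degree, and $H^1(\mathbf{P}^1,f^*T^{1,0}X)=0$. Thus the linearized Cauchy-Riemann operator at $f$ is surjective. By the implicit function theorem, $f$ can be perturbed to a non-constant holomorphic sphere for any complex structure sufficiently close to that of $X$ near $f(\mathbf{P}^1)$ (see \cite[Chapter 3]{MS}). By a diagonal argument $X$ is a smooth pointed limit, complex structures included, of rescalings of the manifolds $(M,\omega(t))$. We obtain a non-constant holomorphic sphere in $M$, which is a contradiction.
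\end{proof}

Since the Ricci curvature stays non-negative, $\omega(t)$ is non-increasing in $t$. We next show that on a ball of radius $R$ it shrinks in every direction within time comparable to $R^2$. The use of Cao's Harnack inequality to control the eigenvalues of $t\,\Ric$ is due to Chau-Tam~\cite{CT}.

\begin{prop}\label{prop:shrink}
Given $p\in M$, there is a constant $\Lambda\geq2$ such that for all $R\geq1$ we have $\omega(\Lambda R^2)\leq\frac12\omega$ on the ball $B(p,R)$ of the initial metric.
\end{prop}

\begin{proof}
Cao's inequality~\cite{Cao} for complete flows with bounded non-negative bisectional curvature states that for every $(1,0)$-vector $Y$,
\[ \partial_tR_{j\bar k}+R_{j\bar l}R_{l\bar k}+\nabla_lR_{j\bar k}Y^l+\nabla_{\bar l}R_{j\bar k}\overline{Y^l}+R_{j\bar kl\bar m}Y^l\overline{Y^m}+\frac1tR_{j\bar k}\geq0 . \]
It holds for our flow, as we see by starting at time $\epsilon$ and letting $\epsilon\to0$.

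Let $x(t)$ be a path with velocity $Y+\overline Y$. Transport a unit $(1,0)$-vector $v$ along it by $\nabla_tv=\frac12\Ric(v)$, using the connection of $\omega(t)$ at time $t$. Then $v$ remains a unit vector for $\omega(t)$. Non-negativity of the bisectional curvature gives $R(v,\bar v,Y,\overline Y)\leq|Y|^2\Ric(v,\bar v)$, so Cao's inequality implies
\begin{equation}\label{eq:ode}
\frac d{dt}\big(t\,\Ric(v,\bar v)\big)\geq-|Y|^2_{\omega(t)}\;t\,\Ric(v,\bar v).
\end{equation}

Let $\lambda\geq0$ be the least eigenvalue of $\Ric(\omega(1))$ with respect to $\omega(1)$ at $p$. We claim that $\lambda>0$. By \eqref{eq:ode}, a null vector of the Ricci tensor remains null when it is transported backwards in time. Suppose that $v\ne0$ is null at $(p,1)$. Along the constant path $v$ does not change, so it is null at $(p,t)$ for all $0<t\leq1$. Given any curve from $p$ to a point $x$, transport $v$ along it from $(p,2\epsilon)$ to $(x,\epsilon)$, and let $\epsilon\to0$. We find that the $\omega$-parallel transport of $v$ along the curve is null for $\rho$. These vectors span a non-zero parallel subbundle, so $\rho=0$ by irreducibility. Then all bisectional curvatures vanish and $M$ is flat, which is a contradiction.

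Now let $x\in B(p,R)$ and $t\geq2R^2$. Join $p$ to $x$ by a minimizing $\omega$-geodesic, parametrized by $[1,t]$ at constant speed. The metrics are non-increasing, so the integral of $|Y|^2$ along this path is at most $R^2/(t-1)\leq1$. Integrating \eqref{eq:ode} gives
\[ \Ric(\omega(t))\geq\frac{\lambda}{e\,t}\,\omega(t)\quad\text{at }x . \]
By the flow equation, $\omega(t)\leq(2R^2/t)^{\lambda/e}\omega$ on $B(p,R)$ for $t\geq2R^2$. We can take $\Lambda=2^{1+e/\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $R\geq1$ and $T=\Lambda R^2$, and define
\[ \alpha=\frac12\rho+\frac1{2T}\int_0^T\Ric(\omega(t))\,dt=\frac12\rho+\frac{\omega-\omega(T)}{2T}. \]
This form is semipositive on $M$, and by Proposition~\ref{prop:shrink} we have
\begin{equation}\label{eq:dom}
\alpha\geq\frac12\rho+\frac{\omega}{4\Lambda R^2}\quad\text{on }B(p,R).
\end{equation}

Set $f_t=\log(\omega(1)^n/\omega(t)^n)$, so that $\Ric(\omega(t))=\Ric(\omega(1))+\ddb f_t$. For $t\leq1$ we have $f_t\leq0$. On $M\times[1,T]$ the function $f_t$ is bounded, because its time derivative is the scalar curvature. Therefore
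\[ \alpha=\Ric(\omega(1))+\ddb F,\qquad F=\frac12f_0+\frac1{2T}\int_0^Tf_t\,dt, \]
with $F$ smooth and bounded above. Proposition~\ref{prop:mass}, applied to the fixed metric $\omega(1)$, gives $\int_M\alpha^n\leq C_0$ with $C_0$ independent of $R$. All terms in the $n$-th power of the right hand side of \eqref{eq:dom} are non-negative, so for each $k$,
\[ \int_{B(p,R)}\rho^k\wedge\omega^{n-k}\leq2^k(4\Lambda)^{n-k}C_0\,R^{2n-2k}. \qedhere \]
\end{proof}

\end{document}
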